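\documentclass{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\DD}{{\mathbb D}^{d+1}}
\newcommand{\Sph}{{\mathbb S}^d_\infty}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\Leb}{{\rm Leb}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\vol}{{\rm vol}}

\begin{document}

\title[Random walks on hyperbolic laminations]
{The singularity dichotomy for random walks on compact hyperbolic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}


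\begin{abstract}
By a theorem of Matsumoto, an ergodic harmonic measure of a compact
hyperbolic lamination has one of two types. We show that the type decides
the singularity problem for random walks on the leaves. We consider walks
with separated states, bounded steps and exponentially decaying transition
probabilities. In type II, every such walk has singular hitting measures on
almost every leaf. In type I, there is a reversible one whose hitting
measures are equivalent to the Lebesgue measure. No periodicity and no
transverse invariant measure is assumed. We also obtain a uniform dimension
drop for all such walks on hyperbolic manifolds with injectivity radius
bounded above, and we show that in type II the horospheres are ergodic.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\LL,g)$ be a compact hyperbolic lamination. Thus $M$ is a compact
metric space, and the leaves are oriented manifolds of curvature $-1$ and of
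dimension $d+1\geq2$, covered by the hyperbolic space $\DD$. A harmonic
measure $m$ in the sense of [G] determines a positive harmonic function on
the universal cover of a typical leaf, and hence a measure $\mu$ on the
sphere at infinity $\Sph$. Matsumoto [Ma] proved that for ergodic $m$ there
are only two possibilities. Either $\mu$ is almost always a point mass
({\em type I}), or it almost always has full support ({\em type II}).
Measures coming from transverse invariant measures are of type II, and so
are many measures on laminations which have no transverse invariant measure.

The Brownian motion of a leaf hits $\Sph$ in the Lebesgue class. We ask when
a discrete walk with bounded steps can do the same.

\begin{definition}\label{walk}
Let $C\geq1$. A {\em $C$-walk} is a Markov chain on a set
$\Lambda\subset\DD$ whose transition probabilities $p$ satisfy the following.

(W1) Distinct points of $\Lambda$ are at distance at least $1/C$.

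(W2) $p(z,z')=0$ if $\dist(z,z')>C$.

(W3) The $n$-step probabilities satisfy $p^{(n)}(z,z')\leq Ce^{-n/C}$.

\noindent
A {\em leafwise walk} is a Borel assignment of a $C$-walk to the universal
cover of each leaf, invariant by the deck transformations, with one constant
$C$ for all the leaves. (See Sect.\ 4 for details.)
\end{definition}

A $C$-walk started at $z$ converges to a random point of $\Sph$, whose law
$\nu_z$ is the {\em hitting measure}. Walks on nets of $\DD$ with
conductances bounded above and below are $C$-walks (Lemma \ref{cheeger}).
In general we assume neither reversibility nor irreducibility.
Here is our main result.

\begin{theorem}\label{main}
Let $m$ be an ergodic harmonic measure of a compact hyperbolic lamination.

{\rm (1)} If $m$ is of type II, then for every leafwise walk, all the hitting
measures on $m$-a.a.\ leaf are singular to the Lebesgue measure.

{\rm (2)} If $m$ is of type I, then there is a leafwise walk which on
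$m$-a.a.\ leaf is a reversible irreducible walk on a net, with hitting
measures equivalent to the Lebesgue measure.
\end{theorem}

The next two theorems have no exceptional set. We write $\dim\nu\leq s$ if
$\nu$ is carried by a set of Hausdorff dimension at most $s$.

\begin{theorem}\label{every}
Assume that $(M,\LL,g)$ has no ergodic harmonic measure of type I. Then for
every continuous leafwise walk there is $\varepsilon>0$ such that all the
hitting measures on all the leaves satisfy $\dim\nu_z\leq d-\varepsilon$.
\end{theorem}

\begin{theorem}\label{confined}
For any $d$, $C$ and $R$ there is $\varepsilon>0$ with the following property.
If the injectivity radius of a hyperbolic manifold $\Gamma\backslash\DD$ is
everywhere at most $R$, then every $\Gamma$-invariant $C$-walk satisfies
$\dim\nu_z\leq d-\varepsilon$.
\end{theorem}

The manifold may have infinite volume, and the transition probabilities may
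vary over it with no pattern.

We also show that type II measures share another property of lattices. It
is a measurable form of Hedlund's theorem, whose topological form for
laminations is studied in [MMV]. Let $\lambda(m)$ be the canonical lift of $m$
to the leafwise unit tangent bundle (Sect.\ 2).

\begin{theorem}\label{horo}
If $m$ is ergodic and of type II, then the stable horospherical lamination
is ergodic and the geodesic flow is mixing with respect to $\lambda(m)$.
\end{theorem}

For a single closed leaf, our question is the singularity conjecture of
Kaimanovich and Le Prince [KL] on finitely supported walks on lattices.
With unbounded steps the Lebesgue class does occur [F]. The conjecture was
proved for cocompact Fuchsian groups by B\'enard [Be] and by Kosenko and
Tiozzo [KT]. Bogachev [Bo] proved it for cocompact lattices with a convex
cocompact codimension one subgroup, which covers $d=2$. Theorem
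\ref{confined} includes all cocompact lattices (Example \ref{lattice}).
Sakamoto [S] proved singularity for the Poisson--Voronoi tessellation; that
model violates (W1) and (W2) and is not treated here.

The proofs in [KT], [Bo] and [S] identify an invariant Na\"\i m current with
the Liouville current, so they rest on a transverse invariant measure. From
[KT] and [Bo] we take the idea of factoring the walk through a wall. They use
one wall with a cocompact symmetry group. A leaf has no such wall, and we use
many concentric ones instead, together with the cancellation of Karlin and
McGregor [KM]. The count is close in spirit to that of Colding and Minicozzi
[CM] for harmonic functions of polynomial growth.

Sect.\ 2 recalls the results of [Ma], and Sect.\ 3, which is not used later,
proves Theorem \ref{horo}. In Sect.\ 4 we estimate determinants of hitting
measures. In Sect.\ 5 we study the points at infinity from which a walk
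produces exactly the Lebesgue measure, and show that they are nowhere dense.
Theorems \ref{every} and \ref{confined} are deduced in Sect.\ 6. Sect.\ 7
contains the proof of Theorem \ref{main}, followed by examples and questions.

\section{Harmonic measures and the frame bundle}

We use the upper half space model $\DD=\{z=(\eta,y);\ \eta\in\R^d,\ y>0\}$,
with base point $o=(0,1)$ and $\Sph=\R^d\cup\{\infty\}$. The height of $z$ is
denoted by $y(z)$ and its Euclidean norm by $|z|$. The open ball of $\R^d$ of
radius $R$ about $0$ is denoted by $B(R)$. Let $G$ be the group of orientation
preserving isometries, and $A\subset G$ the solvable subgroup of the maps
$$b_{\eta,y}(z)=\eta+yz.$$
Let $k_\xi$ be the minimal positive harmonic function with pole $\xi\in\Sph$.
Up to a constant factor, $k_\infty=y^d$.

Let $N$ be the leafwise unit tangent bundle. A lift of a vector to $\DD$ is
written $(z,\xi)$, where $z$ is its base point and $\xi$ its forward endpoint.
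Fixing $\xi$ gives the leaves of the {\em stable lamination} of $N$. A
probability measure on $N$ is {\em pointed harmonic} if its conditional
measures on the stable plaques are proportional to $k_\xi\vol$.

The leafwise density of a harmonic measure $m$ extends to a positive harmonic
function on the universal cover of a typical leaf. Normalize this function and
the $k_\xi$ to be $1$ at a lift of $x\in M$. Then it equals
$\int k_\xi\,d\mu_x(\xi)$ for a probability measure $\mu_x$, which we regard
as a measure on the unit tangent sphere at $x$. The {\em canonical lift} of $m$
is $\lambda(m)=\int\mu_x\,dm(x)$. Ergodic harmonic measures are the extreme ones.

\begin{theorem}[{[Ma], Theorems 1.2, 5.6 and 5.7}]\label{mat}
{\rm (1)} The projection $N\to M$ induces a bijection from the pointed harmonic
measures to the harmonic measures, with inverse $m\mapsto\lambda(m)$.

{\rm (2)} If $m$ is ergodic, then either $\mu_x$ is a point mass for
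$m$-a.a.\ $x$, or $\mu_x$ has full support for $m$-a.a.\ $x$.
\end{theorem}

Let $F$ be the compact space of positive orthonormal frames of the leaves. A
frame $f$ is the same as an orientation preserving locally isometric covering
$\pi_f$ from $\DD$ to a leaf. The group $G$ acts continuously on $F$ by
$\pi_{fg}=\pi_f\circ g$. Sending $f$ to the image of the vector $(o,\infty)$
identifies $N$ with $F/SO(d)$. Denote by $\hat m$ the $SO(d)$-invariant lift
of $\lambda(m)$ to $F$. For $d=1$ the next lemma is due to Bakhtin and
Mart\'\i nez [BM].

\begin{lemma}\label{frame}
The map $m\mapsto\hat m$ is an affine bijection from the harmonic measures to
the probability measures on $F$ invariant by $A$ and $SO(d)$. If $m$ is
ergodic, every element of $L^\infty(\hat m)$ invariant by $A$ and $SO(d)$ is
constant.
\end{lemma}

\begin{proof}
Over a local chart $U\times Z$ with $U\subset\DD$, the space $F$ is
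$\{g\in G;\ go\in U\}\times Z$. Its $A$-plaques are given by the cosets $gA$.
Those with $g\infty=\xi$ are permuted simply transitively by $SO(d)$, and each
projects bijectively to the stable plaque of $\xi$. The right Haar measure of
$A$ is $d\eta\,dy/y=k_\infty\vol$, and $b\mapsto gbo$ carries it to a multiple
of $k_\xi\vol$. A measure is $A$-invariant exactly when its conditional
measures on the $A$-plaques are right Haar measures. So a measure on $N$ is
pointed harmonic exactly when its lift is $A$-invariant, and Theorem
\ref{mat} (1) gives the first statement. The second follows because $\hat m$
is extreme when $m$ is.
\end{proof}

\section{Horospheres}

The geodesic flow $\phi_t$ of $N$ is induced by $b_{0,e^t}$, and the stable
horospheres are the images of the orbits of the translations $b_{\eta,1}$.
The following is a variant of the Hopf argument, in which the cross ratio is
used as by Babillot [Ba].

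\begin{proof}[Proof of Theorem \ref{horo}]
Write $\lambda=\lambda(m)$. Let $\psi$ be a bounded Borel function on $N$ which
is constant on the stable horospheres. Choose continuous functions $\psi_n$
with $\sum\|\psi-\psi_n\|_{L^1(\lambda)}<\infty$. By the ergodic theorem there
is a flow invariant conull set $\Omega$ on which the backward Birkhoff averages
of $|\psi-\psi_n|$ exist and tend to $0$ as $n\to\infty$. Hence if
$v,v'\in\Omega$ are backward asymptotic, then
\begin{equation}\label{hopf}
\lim_{T\to\infty}\frac1T\int_0^T|\psi(\phi_{-t}v)-\psi(\phi_{-t}v')|\,dt=0.
\end{equation}

Call $(z,\xi)$ good if for Lebesgue a.a.\ $\eta$ the geodesic from $\eta$ to
$\xi$ lies in $\Omega$. By Lemma \ref{frame} and Fubini's theorem,
$\lambda$-a.a.\ vector is good. Since $\mu_x$ is not a point mass,
$\lambda$-a.a.\ vector $v$ shares its base point with a different good vector.
Choose coordinates in which their forward endpoints are $\infty$ and $0$. Then
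$$
\psi(z,\infty)=\alpha(-\log y(z)),\qquad
\psi(z,0)=\beta\bigl(-\log(y(z)/|z|^2)\bigr)
$$
for bounded functions $\alpha$ and $\beta$. Apply (\ref{hopf}) to the geodesics
from $\eta$ to $\infty$ and from $\eta$ to $0$. We get
$$
\lim_{T\to\infty}\frac1T\int_0^T|\alpha(t)-\beta(t+s)|\,dt=0
$$
for $s=2\log|\eta|$ and a.a.\ $\eta$, hence for a.a.\ $s\in\R$. Every real
number $\tau$ is a difference of two such values of $s$. So the backward
Birkhoff average of $|\psi\circ\phi_\tau-\psi|$ vanishes at $v$. It follows
that $\psi\circ\phi_\tau=\psi$ almost everywhere, and $\psi$ is constant by
Lemma \ref{frame}. This proves the ergodicity.

Now let $\psi\in L^2(\lambda)\subset L^2(\hat m)$ have mean zero. Its projection
to the translation invariant functions is $SO(d)$-invariant, hence zero by what
we have shown. So the spectral measure of $\psi$ for the action of $\R^d$ has no
atom at $0$, and $\psi$ is a limit of vectors with spectrum in compact subsets of
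$\R^d\setminus\{0\}$. Since $b_{0,e^t}$ rescales the spectrum, it makes any two
such vectors orthogonal for large $t$. This proves the mixing.
\end{proof}

\section{Walks with bounded steps}

Fix $C$. Constants implied by $O(\cdot)$ in Sects.\ 4 and 5 depend only on $C$
and $d$. Let $\WW$ be the set of $C$-walks, including the empty one. Identify a
walk with the measure $\sum p(z,z')\delta_{(z,z')}$ on $\DD\times\DD$, and use
the vague topology. Convergence thus means local convergence of the state sets
and of the transition probabilities. By (W1) and (W2), $\WW$ is compact and
metrizable, and the isometries act on it continuously.

A {\em leafwise walk} is a Borel map $w:F\to\WW$, for some $C$, such that
$$w(fg)=g^{-1}w(f)\qquad(g\in G).$$
It is called {\em continuous} if this map is continuous.

A {\em net} is a subset of $\DD$ which is $r$-separated and $R$-dense for some
$r,R>0$. A symmetric function $c\geq0$ on pairs of its points defines the
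reversible walk $p(z,z')=c(z,z')/c(z)$, where $c(z)=\sum_{z'}c(z,z')$.

\begin{lemma}\label{cheeger}
Assume that $c\leq C_0$ and that $c(z,z')=0$ if $\dist(z,z')>C_0$. Assume also
that any two points of the net within distance $3R$ are joined by at most two
edges with $c\geq1/C_0$. Then the walk is an irreducible $C$-walk, where $C$
depends only on $d$, $r$, $R$ and $C_0$.
\end{lemma}

\begin{proof}
Only (W3) needs proof. For a finite set $E$ of states, the union $U$ of their
Voronoi cells satisfies ${\rm area}(\partial U)\geq d\,\vol(U)$. Centres of
adjacent cells are within $2R$. So the total conductance of the edges leaving
$E$ is at least a fixed multiple of the cardinality of $E$. By Cheeger's
inequality ([W], Sect.\ 10), the norm of the transition operator on $\ell^2(c)$
is bounded away from $1$. As $c(z)$ is bounded above and below, (W3) follows.
\end{proof}

We denote the path of a walk by $X_n$ and its law when started at $z$ by $P_z$.

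\begin{lemma}\label{local}
{\rm (1)} $X_n$ converges almost surely to a point $X_\infty\in\Sph$. Its law
$\nu_z=\nu^w_z$ depends continuously on the pair $(w,z)$.

{\rm (2)} For any $\varepsilon>0$ there is $K(\varepsilon)$ such that for any
$w\in\WW$ and any state $z$,
$$
P_z\{\,|X_n-z|\leq K(\varepsilon)\,y(z)\ \mbox{for all }n\,\}\geq1-\varepsilon.
$$
In particular $X_\infty\neq\infty$ almost surely.
\end{lemma}

\begin{proof}
We may assume $z=o$. A ball of radius $s$ contains $O(e^{ds})$ states. Put
$\kappa=1/(2dC)$, and let $E_n$ be the event that $\dist(o,X_j)>\kappa j$ for all
$j\geq n$. By (W3), its complement has probability $O(e^{-n/2C})$. A step which
starts at a large distance $s$ from $o$ changes the direction seen from $o$ by
$O(e^{-s})$. So on $E_n$ the direction changes by $O(e^{-\kappa n})$ in total
after time $n$. Thus $X_n$ converges in the compactified space, at a rate
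independent of $w$. The law of $X_n$ is continuous in $(w,z)$, and (1) follows.

For (2), let $s$ be large and $n=\lceil s/\kappa\rceil$. The half space
$H=\{|\zeta|\geq e^s\}$ is at distance $s$ from $o$, and is seen from $o$ within an
angle $O(e^{-s})$ of the vertical. Suppose that $E_n$ holds and $X_j\in H$. Let $i$
be the least index such that $X_i,\dots,X_j$ are all at distance at least $s$ from
$o$. Then $s\leq\dist(o,X_i)\leq s+C$. Between the times $i$ and $j$ the direction
changes by $O(ne^{-s}+e^{-\kappa n})=O(se^{-s})$. Hence $X_i$ belongs to a fixed set
of $O(s^d)$ states. None of them can be reached before time $s/C$, so by (W3) each is
visited with probability $O(e^{-s/C^2})$. The probability of ever entering $H$ is
therefore $O(e^{-n/2C}+s^de^{-s/C^2})$, which tends to $0$ as $s\to\infty$.
\end{proof}

Put $K=K(1/2)$. For a measure $a$ on the states, write $\nu_a=\sum a(z)\nu_z$.
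For finite measures $\sigma_1,\dots,\sigma_k$ on one space, write
$$
\sigma_1\wedge\dots\wedge\sigma_k
=\sum_{\pi\in S_k}{\rm sgn}(\pi)\,\sigma_{\pi(1)}\otimes\dots\otimes\sigma_{\pi(k)}.
$$

\begin{proposition}\label{upper}
For each integer $J\geq2$ there is a number $k_J=O(J^{d-1}\log J)$ with the following
property. Let $w\in\WW$, and let $a_1,\dots,a_k$ be measures of mass at most $\Theta$
on the states in $\{|z|\geq2\}$. Then the total variation of
$\nu_{a_1}\wedge\dots\wedge\nu_{a_k}$ on $B(1)^k$ is at most
$$k!\,\Theta^k\,2^{-J(k-k_J)}.$$
\end{proposition}

\begin{proof}
For $0\leq j\leq J$, put $r_j=2-j/J$, and let $\tau_j$ be the first time $n\geq 0$ at
which $|X_n|<r_j$. Let $a_{i,j}$ be the distribution of $X_{\tau_j}$ on
$\{\tau_j<\infty\}$ for the walk started from $a_i$. By (W2), it is carried by the set
$\Lambda_j$ of states within distance $C$ of the hemisphere $|z|=r_j$.

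Call $z\in\Lambda_j$ {\em low} if $(K+e^C)y(z)\leq1/J$. The other points of $\Lambda_j$
lie within distance $C$ of a ball of radius $\log J+O(1)$ in the hemisphere, which is a
hyperbolic space of dimension $d$. By (W1), their number is at most some
$k_J=O(J^{d-1}\log J)$. Every $z\in\Lambda_j$ satisfies $|z|\geq r_j-e^Cy(z)$. So for
$j<J$, Lemma \ref{local} (2) gives
\begin{equation}\label{half}
P_z\{\tau_{j+1}<\infty\}\leq1/2\qquad\mbox{if $z\in\Lambda_j$ is low}.
\end{equation}

Let $\alpha_j=a_{1,j}\wedge\dots\wedge a_{k,j}$, and let
$Q_j(z,z')=P_z\{\tau_{j+1}<\infty,\ X_{\tau_{j+1}}=z'\}$. The strong Markov property
gives $a_{i,j+1}=a_{i,j}Q_j$, and so $\alpha_{j+1}=\alpha_jQ_j^{\otimes k}$. Being
antisymmetric, $\alpha_j$ vanishes on the $k$-tuples with a repeated entry. Any other
$k$-tuple in $\Lambda_j^k$ has at least $k-k_J$ low entries. By (\ref{half}), the total
variations satisfy
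$$\|\alpha_{j+1}\|\leq2^{-(k-k_J)}\|\alpha_j\|.$$
Also $\|\alpha_0\|\leq k!\,\Theta^k$. A path which converges to a point of $B(1)$ has
$\tau_J<\infty$. So on $B(1)^k$ the measure $\nu_{a_1}\wedge\dots\wedge\nu_{a_k}$ is the
image of $\alpha_J$ by a Markov kernel, which does not increase the total variation.
\end{proof}

\section{Lebesgue poles}

For $\xi\in\Sph$, let $\Leb_\xi$ be the image of the Lebesgue measure $\Leb$ of $\R^d$
by an isometry which sends $\infty$ to $\xi$. It is well defined up to a constant factor.
For $\xi\neq0$, put $u=\xi/|\xi|^2$, with $u=0$ if $\xi=\infty$. Then we can take
\begin{equation}\label{Phi}
\Leb_\xi=\Phi(u,\eta)\,d\eta,\qquad
\Phi(u,\eta)=(1-2u\cdot\eta+|u|^2|\eta|^2)^{-d},
\end{equation}
since $\Phi(u,\eta)=|\xi|^{2d}|\xi-\eta|^{-2d}$ for finite $\xi$.

\begin{definition}
A point $\xi\in\Sph$ is a {\em Lebesgue pole} of $w\in\WW$ if there are finite positive
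measures $a_n$ on the states, with supports tending to $\xi$, such that
$\nu_{a_n}\to\Leb_\xi$ vaguely on $\Sph\setminus\{\xi\}$.
\end{definition}

This notion is equivariant under isometries. The next lemma turns the limit into an
equality, even if the walk varies with $n$. Put $K_1=(1+K)e^C$.

\begin{lemma}\label{sweep}
Let $w_n\to w$ in $\WW$. Let $a_n$ be finite positive measures on the states of $w_n$,
with supports tending to $\xi$, such that $\nu^{w_n}_{a_n}\to\Leb_\xi$ vaguely on
$\Sph\setminus\{\xi\}$. Suppose $0<K_1R<|\xi|\leq\infty$. Then there is a positive measure
$a$ on the states of $w$ in $\{|z|\geq R\}$, of mass at most $2\,\Leb_\xi(B(K_1R))$, such
that $\nu^w_a=\Leb_\xi$ on $B(R)$.
\end{lemma}

\begin{proof}
For large $n$, the measure $a_n$ is carried by $\{|z|>e^CR\}$. Start $w_n$ from $a_n$, and
let $a'_n$ be the distribution of the first visit to $\{|z|\leq e^CR\}$. As $\log|z|$ is
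$1$-Lipschitz for the hyperbolic metric, $a_n'$ is carried by the shell
$R\leq|z|\leq e^CR$. We have $\nu^{w_n}_{a_n'}\leq\nu^{w_n}_{a_n}$, with equality on $B(R)$.
From a state in the shell, the walk ends in the closure of $B(K_1R)$ with probability at
least $1/2$. So the upper limit of the masses of $a'_n$ is at most $2\,\Leb_\xi(B(K_1R))$.
Pass to a subsequence along which $a'_n$ converges vaguely in $\DD$ to a measure $a$.

Let $\varphi$ be continuous with compact support in $B(R)$. By Lemma \ref{local} (2),
$\nu_z(\varphi)\to0$ as $y(z)\to0$ with $z$ in the shell, uniformly over $\WW$. On a compact
part of the shell we can pass to the limit by Lemma \ref{local} (1). Hence
$\nu^w_a(\varphi)=\lim\nu^{w_n}_{a'_n}(\varphi)=\Leb_\xi(\varphi)$.
\end{proof}

Taking $\xi=\infty$ and letting $R\to\infty$, we get the first statement below. The second
follows from it by a diagonal choice.

\begin{corollary}\label{closed}
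If the assumptions of Lemma \ref{sweep} hold with $\xi=\infty$, then $\infty$ is a Lebesgue
pole of $w$. The walks which have $\infty$ as a Lebesgue pole form a closed subset of $\WW$.
\end{corollary}

We now bound the determinants of $\Phi$ from below. This is a quantitative counterpart of
the injectivity lemma in [Bo], Sect.\ 5.

\begin{lemma}\label{lower}
Let $0<\rho<1$, $n\geq1$, $k=n^d$ and $\delta=\rho/(4dn)$. There are cubes
$I_1,\dots,I_k\subset B(\rho)$ of side $\delta$ such that the averages $\Phi_{ij}$ of $\Phi$
over $I_i\times I_j$ satisfy
$$\det(\Phi_{ij})\geq c_d^{\,k}\,\delta^{dnk},$$
where $c_d>0$ depends only on $d$.
\end{lemma}

\begin{proof}
The Bergman kernel of the Lie ball
$$\{\zeta\in{\mathbb C}^d;\ 1-2|\zeta|^2+|\zeta\cdot\zeta|^2>0,\ |\zeta\cdot\zeta|<1\}$$
is, at real points, a positive multiple of $\Phi$ ([H], Chapter IV). The Lie ball lies in
the unit polydisc. Restriction of holomorphic functions decreases the $L^2$ norm, so the
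Bergman kernel of the smaller domain minus that of the larger is positive semidefinite. The
kernel of the polydisc is $\pi^{-d}\sum_\alpha\prod_l(\alpha_l+1)\,u^\alpha\eta^\alpha$.
Therefore
$$\Phi(u,\eta)-c_d\sum_{\alpha\in\{0,\dots,n-1\}^d}u^\alpha\eta^\alpha$$
is a positive semidefinite kernel on $B(1)$.

Take for the cubes all the products of $d$ of the intervals $[2j\delta,(2j+1)\delta]$,
$0\leq j<n$. Let $V_{jl}$ be the average of $t^l$ over the $j$-th interval, $0\leq l<n$. Then
$\det V$ is an average of Vandermonde determinants, so $\det V\geq\delta^{n(n-1)/2}$. We have
$(\Phi_{ij})\geq c_d(VV^T)^{\otimes d}$ as symmetric matrices. Hence
$$\det(\Phi_{ij})\geq c_d^{\,k}(\det V)^{2dn^{d-1}}\geq c_d^{\,k}\delta^{dnk}.\qedhere$$
\end{proof}

\begin{theorem}\label{nowhere}
The Lebesgue poles of a $C$-walk are nowhere dense in $\Sph$.
\end{theorem}

\begin{proof}
Suppose not. After an isometry, they are dense in $\{|\xi|>4K_1\}$. Put $\rho=1/(4K_1)$.
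For $|u|<\rho$ and $|\eta|\leq2K_1$ we have $\Phi(u,\eta)\leq4^d$. Apply Lemma \ref{sweep}
with $w_n=w$ and $R=2$. For a dense set of $u\in B(\rho)$ it gives a measure $a_u$ on the
states in $\{|z|\geq2\}$, of mass at most a constant $\Theta$, such that
$\nu_{a_u}=\Phi(u,\eta)\,d\eta$ on $B(2)$. By Proposition \ref{upper},
$$
\int_{B(1)^k}\bigl|\det\bigl(\Phi(u_i,\eta_j)\bigr)\bigr|\,d\eta_1\cdots d\eta_k
\leq k!\,\Theta^k\,2^{-J(k-k_J)}.
$$
By continuity this holds for all $u_1,\dots,u_k\in B(\rho)$.

Take $k=n^d$, $\delta$ and the cubes of Lemma \ref{lower}. By multilinearity,
$\det(\Phi_{ij})$ is the average of $\det(\Phi(u_i,\eta_j))$ over $u_i\in I_i$ and
$\eta_j\in I_j$. Hence
$$c_d^{\,k}\delta^{dnk}\leq\delta^{-dk}\,k!\,\Theta^k\,2^{-J(k-k_J)}.$$
Taking logarithms, we get $J(k-k_J)\leq O(kn\log n)$. Now choose
$J=\lceil n(\log n)^2\rceil$. Then $k_J=O(n^{d-1}(\log n)^{2d-1})$, which is at most $k/2$
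for large $n$. So $J=O(n\log n)$, which is absurd.
\end{proof}

For a leafwise walk $w$, put
$$\PP=\{f\in F;\ \infty\mbox{ is a Lebesgue pole of }w(f)\}.$$
This set is invariant by $A$ and $SO(d)$. By Corollary \ref{closed} it is Borel, and it is
closed if $w$ is continuous.

\begin{corollary}\label{null}
If $m$ is ergodic and of type II, then $\hat m(\PP)=0$.
\end{corollary}

\begin{proof}
Otherwise $\hat m(\PP)=1$ by Lemma \ref{frame}. Then for $m$-a.a.\ $x$, the endpoint of
$\mu_x$-a.a.\ vector at $x$ is a Lebesgue pole of the walk on the leaf of $x$. Since $\mu_x$
has full support, this contradicts Theorem \ref{nowhere}.
\end{proof}

\section{The dimension of the hitting measures}

\begin{proposition}\label{drop}
Let $\KK\subset\WW$ be closed and $A$-invariant. If $\infty$ is a Lebesgue pole of no walk in
$\KK$, then there is $\varepsilon>0$ such that $\dim\nu^w_z\leq d-\varepsilon$ for all
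$w\in\KK$ and all states $z$.
\end{proposition}

\begin{proof}
Cubes are half open here. We claim that there is an integer $q\geq2$ with the following
property. Let $w\in\KK$, let $z$ be a state, and let $I\subset\R^d$ be a cube of side at most
$y(z)$ with $\nu_z(I)>0$. Divide $I$ into $q^d$ equal cubes $I'$. Then
\begin{equation}\label{uneven}
\max_{I'}\bigl|\,q^d\nu_z(I')/\nu_z(I)-1\,\bigr|\geq1/q.
\end{equation}

If not, there is a counterexample $(w_q,z_q,I_q)$ for each $q$. Using $A$, we may assume that
$I_q$ has centre $0$ and side $\sqrt q$. Then $y(z_q)\geq\sqrt q$, and the small cubes have side
$1/\sqrt q$. So $q^{d/2}\nu_{z_q}/\nu_{z_q}(I_q)$ tends vaguely to $\Leb$. By Corollary
\ref{closed}, $\infty$ is a Lebesgue pole of any limit point of $w_q$. This proves the claim.

The rest is Bourgain's argument [Bou]. By (\ref{uneven}), the Cauchy--Schwarz inequality is
uniformly strict: there is $\theta<1$, depending only on $q$ and $d$, such that
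$$\sum_{I'}\nu_z(I')^{1/2}\leq\theta q^{d/2}\nu_z(I)^{1/2}.$$
Start with a cube of side $y(z)$ and divide it $n$ times. The sum of $\nu_z(I)^{1/2}$ over the
resulting cubes is at most $(\theta q^{d/2})^n$. Choose $\varepsilon\in(0,d)$ with
$\theta q^{\varepsilon/2}<1$. The cubes with $\nu_z(I)\leq q^{-(d-\varepsilon)n}$ have total
mass at most $(\theta q^{\varepsilon/2})^n$. There are at most $q^{(d-\varepsilon)n}$ other
cubes. By the Borel--Cantelli lemma, $\nu_z$-a.a.\ point of the initial cube lies in one of the
latter for all large $n$. Such points form a set of dimension at most $d-\varepsilon$. Countably
many initial cubes cover $\R^d$, which carries $\nu_z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{every}]
Suppose that the compact set $\PP$ is nonempty. The group generated by $A$ and $SO(d)$ is
amenable, so it preserves a probability measure on $\PP$. These measures form a closed face of
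the compact convex set of all its invariant probability measures on $F$. By the Krein--Milman
theorem and Lemma \ref{frame}, there is an ergodic harmonic measure $m$ with $\hat m(\PP)=1$.
By Corollary \ref{null} and Theorem \ref{mat} (2), it is of type I, contrary to the assumption.
So $\PP$ is empty, and Proposition \ref{drop} applies to $\KK=w(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{confined}]
Let $\KK$ be the set of $w\in\WW$ such that for every $z\in\DD$, some isometry $g$ preserving $w$
satisfies $2R\leq\dist(z,gz)\leq4R$. It is closed and invariant by isometries. It contains the
$\Gamma$-invariant walks. Indeed some $\gamma\in\Gamma\setminus\{1\}$ moves $z$ by at most $2R$, and
we take the first power of $\gamma$ which moves $z$ by at least $2R$. By Proposition \ref{drop}, it
suffices to show that no $w\in\KK$ has a Lebesgue pole.

Suppose that $w$ has one. Then its states accumulate at every point of $\Sph$, so some $d+2$ of
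them lie in no hyperplane. By (W1), a symmetry of $w$ close to the identity fixes these states and
is trivial. Thus the symmetry group of $w$ is discrete. Its limit set is $\Sph$. For otherwise some
point of $\Sph$ would have a neighbourhood in $\DD\cup\Sph$ disjoint from all its nontrivial
translates, and such a neighbourhood contains a ball of radius $4R$. So all the orbits of the
symmetry group in $\Sph$ are dense. The Lebesgue poles are then dense, contradicting Theorem
\ref{nowhere}.
\end{proof}

\section{The dichotomy}

\begin{proof}[Proof of Theorem \ref{main} {\rm (1)}]
The dilation $b_{0,1/2}$ preserves $\hat m$. Apply the Poincar\'e recurrence theorem to the
preimages by $w$ of a countable base of $\WW$. For $\hat m$-a.a.\ $f$ we obtain a sequence
$y_n\to0$ with
\begin{equation}\label{recur}
w(fb_{0,y_n})\to w(f).
\end{equation}
By Corollary \ref{null}, there is a conull Borel set $F^*$ of such frames which is disjoint from
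$\PP$. The translations also preserve $\hat m$. So for $\hat m$-a.a.\ $f$ we have
$fb_{\eta,1}\in F^*$ for Lebesgue a.a.\ $\eta$. Fix such an $f$.

Suppose that some hitting measure of $w(f)$ is not singular. By the Lebesgue differentiation theorem,
there is a set of $\eta$ of positive measure at which its blow-ups tend to a positive multiple of
$\Leb$. Choose one with $f'=fb_{\eta,1}\in F^*$. Then for some state $z$ of $w(f')$ and some $s>0$,
$$
y^{-d}\int\varphi(\zeta/y)\,d\nu_z(\zeta)\to s\,\Leb(\varphi)\qquad(y\to0)
$$
for all $\varphi\in C_c(\R^d)$. Take $y_n$ as in (\ref{recur}) for $f'$. The point $z/y_n$ is a state
of $w_n=w(f'b_{0,y_n})$ and tends to $\infty$. For $a_n=s^{-1}y_n^{-d}\delta_{z/y_n}$ we have
$\nu^{w_n}_{a_n}\to\Leb$. Corollary \ref{closed} gives $f'\in\PP$, a contradiction.

Thus for $\hat m$-a.a.\ $f$ all the hitting measures of $w(f)$ are singular. This property depends
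only on the leaf, and $\hat m$ projects to $m$.
\end{proof}

For type I, we build a network in which the electrical current from the distinguished point at
infinity follows the geodesics.

\begin{proposition}\label{build}
To each $r$-separated $R$-dense set $\Lambda\subset\DD$ and each $\xi\in\Sph$ one can associate a
reversible irreducible $C$-walk on $\Lambda$ whose hitting measures are equivalent to the Lebesgue
measure. The association is Borel and commutes with isometries, and $C$ depends only on $d$, $r$ and $R$.
\end{proposition}

\begin{proof}
Take $\xi=\infty$, and put $h=y^d$ and $T=8R+1$. Let $U_{\eta,t}$ be the uniform probability on the
points of $\Lambda$ within distance $4R$ of $(\eta,e^t)$. Define
$$
j(z,z')=\int_{\R^d}\int_\R U_{\eta,t}(z)\,U_{\eta,t-T}(z')\,dt\,d\eta.
$$
Then
\begin{equation}\label{kirchhoff}
\sum_{z'}j(z,z')=\sum_{z'}j(z',z)=\iint U_{\eta,t}(z)\,dt\,d\eta,
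\end{equation}
and this is at most a constant times $h(z)$. If $j(z,z')>0$, then $\dist(z,z')\leq2T$ and
$y(z')\leq y(z)/e$. For such pairs put
$$c(z,z')=c(z',z)=\frac{j(z,z')}{h(z)-h(z')},$$
and put $c=0$ for all the other pairs. The function $c$ is bounded. A similarity multiplies $j$ and $h$
by the same factor, so $c$ depends only on $\Lambda$ and $\xi$.

Let $z_1=(\eta_1,y_1)$ and $z_2$ be points of $\Lambda$ within distance $3R$. Choose $z'\in\Lambda$
within $R$ of $z_1^-=(\eta_1,e^{-T}y_1)$. If $(\eta,e^{t-T})$ is within $R$ of $z_1^-$, then
$(\eta,e^t)$ is within $R$ of $z_1$. For these $(\eta,t)$, the numbers $U_{\eta,t}(z_1)$,
$U_{\eta,t}(z_2)$ and $U_{\eta,t-T}(z')$ are bounded below. These $(\eta,t)$ form a set whose measure is
a constant times $h(z_1)$. Hence $c(z_1,z')$ and $c(z_2,z')$ are bounded below, and by Lemma
\ref{cheeger} we have an irreducible $C$-walk.

Let $P$ be its transition operator. By (\ref{kirchhoff}), $Ph=h$. So $h_1=\min(h,1)$ is superharmonic, and
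$$a(z)=c(z)\,(h_1-Ph_1)(z)$$
is a positive measure, which vanishes where $y(z)\leq e^{-2T}$. We shall show that
\begin{equation}\label{exact}
\nu_a=T\cdot\Leb.
\end{equation}
By irreducibility the measures $\nu_z$ are mutually equivalent, so (\ref{exact}) will finish the proof.

Since $y(X_n)\to0$ almost surely, $P^nh_1\to0$. By reversibility, the expected number of visits to $z$
of the walk started from $a$ is
$$c(z)\sum_{n\geq0}P^n(h_1-Ph_1)(z)=c(z)h_1(z).$$
Let $\varphi$ be a compactly supported Euclidean Lipschitz function on the closed half space, vanishing
for $y\geq e^{-2T}$. Then $\varphi(X_0)=0$. Summing the increments of $\varphi$ along the path gives
$$
\nu_a(\varphi)=\sum_{z,z'}c(z,z')h(z)\bigl(\varphi(z')-\varphi(z)\bigr)
=\sum_{z,z'}j(z,z')\bigl(\varphi(z')-\varphi(z)\bigr).
$$
The sums converge absolutely. Indeed the terms are bounded by a constant times $y(z)^{d+1}$, and they
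vanish outside a Euclidean bounded set. Put $\bar\varphi(\eta,t)=\sum_zU_{\eta,t}(z)\varphi(z)$. This
function vanishes for large $t$ and tends to $\varphi(\eta,0)$ as $t\to-\infty$. So the last sum equals
$$
\iint\bigl(\bar\varphi(\eta,t-T)-\bar\varphi(\eta,t)\bigr)\,dt\,d\eta=T\int\varphi(\eta,0)\,d\eta,
$$
which proves (\ref{exact}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm (2)}]
Choose finitely many compact local transversals whose union is within bounded leafwise distance of every
point of $M$. For some $r>0$, each of them lifts to an $r$-separated set in the universal cover of any
leaf. Go through them in order, deleting from each the points within leafwise distance $r$ of the points
already kept. We get a Borel set which lifts to a net $\Lambda$, with fixed constants, in the universal
cover of every leaf.

Since $m$ is of type I, the universal cover of $m$-a.a.\ leaf has a distinguished point $\xi$ at infinity,
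the support of $\mu$. It is fixed by the deck transformations and varies measurably ([Ma], Lemmas 5.2 and
5.3). Discarding a saturated null set, we may assume that the dependence is Borel. Apply Proposition
\ref{build} to $(\Lambda,\xi)$, and use the empty walk on the discarded leaves.
\end{proof}

\begin{example}
Let the fundamental group $\Gamma$ of a closed hyperbolic surface act on a compact metric space $Z$, with
nontrivial kernel and with no invariant probability measure. The ergodic harmonic measures of the suspension
are of type II ([Ma], Sect.\ 6). Replace $Z$ by $Z\times\widehat\Gamma$, where $\widehat\Gamma$ is the
profinite completion. Now all the leaves are planes, and there is still no transverse invariant measure.
Taking the product with the Haar measure does not change the leafwise densities, so almost all ergodic
components of the product are of type II. Theorem \ref{main} (1) applies to the walk on a Cayley graph of
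$\Gamma$ with conductances given by any Borel functions on $Z\times\widehat\Gamma$ bounded away from $0$ and
$\infty$.
\end{example}

\begin{example}\label{lattice}
Consider a finitely supported probability measure whose support generates a cocompact lattice. Adding an atom
at the identity does not change the hitting measure. By Kesten's theorem ([W], Sect.\ 12), the walk on a free
orbit is then a $C$-walk. Theorem \ref{confined} applies with a torsion free subgroup of finite index. It also
applies to any nontrivial normal subgroup of a torsion free cocompact lattice. For instance, it covers
arbitrary conductances as in Lemma \ref{cheeger} on an infinite cyclic cover of a closed hyperbolic manifold.
\end{example}

\begin{example}
Let $d=1$. To each dyadic interval attach the point above its midpoint whose height is its length. Move from an
interval to each of its halves with probability $1/2$. This is a $C$-walk, and its hitting measures are the
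normalized Lebesgue measures of the intervals. So the bound on the injectivity radius cannot be dropped from
Theorem \ref{confined}.
\end{example}

Two problems are left open.

\begin{question}
In Theorem \ref{main} (1), must the hitting measures have dimension less than $d$ when the walk is only Borel?
\end{question}

\begin{question}
Does Theorem \ref{main} hold for laminations by complex or quaternionic hyperbolic spaces? There the walls in
Proposition \ref{upper} have too many states for the present argument.
\end{question}

\end{document}
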